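\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Bochner--Riesz means outside obstacles and cylinders]{Sharp Bochner--Riesz summability outside convex obstacles and cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
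We determine the critical index for $L^p$ Bochner--Riesz summability of the Dirichlet Laplacian outside any smooth compact convex body, and outside the cylinder over any such body, for every $p$ and in every dimension. For $p$ near $2$ it is larger than the Euclidean index. Outside a cylinder in $\R^3$, for $p\neq2$, the two agree exactly when $p\geq 10/3$ or $p\leq 10/7$.
\end{abstract}

\maketitle

\section{General setting}

Let $\Omega\subset\R^d$ be the complement of an obstacle with smooth boundary, and let $H=-\Delta_D$ be its Dirichlet Laplacian. The Bochner--Riesz means of order $\delta>0$ are the operators $S^\delta_\lambda=(1-H/\lambda^2)_+^\delta$. The summability problem asks for which $p$ and $\delta$ one has
\begin{equation}\label{BR}
\sup_{\lambda>0}\|S^\delta_\lambda\|_{L^p(\Omega)\to L^p(\Omega)}<\infty .
\end{equation}
For $p<\infty$ this bound gives $S^\delta_\lambda f\to f$ in $L^p$ as $\lambda\to\infty$. Throughout, $\alpha=|\frac12-\frac1p|$.

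When $\Omega=\R^d$, the condition $\delta>d\alpha-\frac12$ is necessary by the work of C.~Herz \cite{Herz}, and the Bochner--Riesz conjecture says that it is sufficient. This was proved for $d=2$ by L.~Carleson and P.~Sj\"olin \cite{CS}, and for $\alpha\geq\frac1{d+1}$ by the argument of C.~Fefferman \cite{Fef} and the Stein--Tomas theorem \cite{Tomas}. S.~Lee \cite{Lee} reached $\alpha\geq\frac1{d+2}$ using T.~Tao's bilinear theorem \cite{Tao}, and further progress includes \cite{GHI}. In 2026 OpenAI announced a proof for $d=3$ \cite{OAI}, and a proof of the stronger local smoothing conjecture in all dimensions (see the exposition \cite{Wang}). These announcements are not used below.

Much less is known in the presence of an obstacle. Gaussian bounds for the heat kernel give \eqref{BR} for $\delta>d\alpha$ on any domain \cite{DOS}. The standard way to do better is to prove a Stein--Tomas estimate for the spectral measure, which yields the Euclidean criterion for $\alpha\geq\frac1{d+1}$; see \cite{COSY}, and \cite{GHS} for asymptotically conic manifolds. Near a strictly convex obstacle the corresponding local estimates are due to H.~Smith and C.~Sogge \cite{SS}. Radial models are studied in \cite{CHSY}. To our knowledge the critical index was not known for $0<\alpha<\frac1{d+1}$ outside any smooth compact obstacle or cylinder, including the disc in $\R^2$ and the round cylinder in $\R^3$. The purpose of this paper is to find it for all convex ones.

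The geometric picture is the following. A beam of frequency $\lambda$ and unit width stays parallel over a distance $\lambda$. A convex mirror of unit size spreads it in all $d-1$ transverse directions, and this prevents any improvement on the Stein--Tomas range. A cylinder spreads the beam in one direction fewer: the frequency along the axis is conserved, so the reflected rays fill a cone. This gain of one dimension turns out to be exactly what the bilinear method requires.

To use Euclidean restriction theory up to the boundary, we start from the scheme by which F.~Iandoli and O.~Ivanovici \cite{II} proved dispersion for waves outside the round cylinder in $\R^3$ (see \cite{IL} for the ball). The Dirichlet solution is extended by zero, so that it becomes a free wave forced by its normal derivative. One then decomposes according to the frequency along the axis, and controls the normal derivative uniformly as the rays become parallel to the axis. In \cite{II} this last step uses the Melrose--Taylor parametrix and Hankel functions. Our cross-section may have flat points, and we use a commutator argument instead. It is related to the boundary layer estimates of M.~Blair \cite{Blair}, and it uses monotone functions of the generator of dilations, as in A.~Soffer's work \cite{Soffer}. The idea of measuring a wave by its $L^2$ mass on boxes of every aperture is borrowed from \cite{GWZ,GHLW}.

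We write $A\lesssim B$ when $A\leq CB$ with $C$ independent of the frequency and scale parameters, and $A\sim B$ when $A\lesssim B\lesssim A$. A \emph{smooth convex body} is a compact convex set with nonempty interior and $C^\infty$ boundary. Its curvature is allowed to vanish. Our results are the following.

\begin{thm}\label{thmcyl}
Let $d\geq3$, let $K\subset\R^{d-1}$ be a smooth convex body and let $\Omega=\R^d\setminus(K\times\R)$. For $1\leq p\leq\infty$ set
\[
\delta_c=\max\Big\{\frac{d-2}{2}\,\alpha,\ d\alpha-\frac12\Big\}.
\]
Then \eqref{BR} holds if $\delta>\delta_c$, while $\limsup_{\lambda\to\infty}\|S^\delta_\lambda\|_{L^p\to L^p}=\infty$ if $0<\delta<\delta_c$. When $d=3$, the latter conclusion also holds for $1_{\cB}S^\delta_\lambda1_{\cB}$, for a suitable fixed ball $\cB$.
\end{thm}

\begin{thm}\label{thmcomp}
Let $d\geq2$, let $K\subset\R^{d}$ be a smooth convex body and let $\Omega=\R^d\setminus K$. For $1\leq p\leq\infty$ set
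\[
\delta_c=\max\Big\{\frac{d-1}{2}\,\alpha,\ d\alpha-\frac12\Big\}.
\]
Then \eqref{BR} holds if $\delta>\delta_c$, while $\limsup_{\lambda\to\infty}\|S^\delta_\lambda\|_{L^p\to L^p}=\infty$ if $0<\delta<\delta_c$.
\end{thm}

For example, the Carleson--Sj\"olin theorem fails outside a disc: the critical index on $L^4$ is $1/8$. Outside a cylinder in $\R^3$ the critical index on $L^3$ is $1/12$, even for local norms.

\begin{rmq}
We do not treat the endpoint $\delta=\delta_c$. When $K$ has positive curvature, the sufficiency part of Theorem \ref{thmcomp} is within reach of \cite{SS,COSY} and nontrapping resolvent bounds, and we claim no novelty for that case.
\end{rmq}

\subsection{The wave extended by zero}\label{secred}
To treat both theorems together, write the obstacle as $\Theta=K\times\R^m$, with $K\subset\R^n$, $n\geq2$, $m\in\{0,1\}$ and $d=n+m$. Points are denoted $X=(x,z)$, and $\vartheta$ is dual to $z$. Then $\delta_c=\max\{\frac{n-1}2\alpha,d\alpha-\frac12\}$, and the two entries agree at
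\[
p_c=\frac{2(d+m+1)}{d+m-1}.
\]
A dilation turns $S^\delta_\lambda$ on $\Omega$ into $S^\delta_1$ on $\lambda\Omega$. For $\tau\geq0$ we decompose
\[
(1-\tau^2)^\delta_+=\beta(\tau)+\sum_{R=2^j\geq16}R^{-\delta}\chi_R(R(\tau-1)),
\]
where $\beta\in C_0^\infty(\R)$ is even and the real functions $\chi_R$ are bounded in $C^\infty_0([-1,1])$. Let $T=\chi_R(R(\sqrt H-1))$, acting on $\lambda\Omega$. By Lemma \ref{lemkernel}, $\beta(\sqrt H)$ is bounded from $L^p$ to $L^q$ for $p\leq q$, and
\begin{equation}\label{kernelT}
|T(X,Y)|\lesssim_N(1+|X-Y|/R)^{-N}.
\end{equation}
In particular we may assume that $R$ is large. Fix a small $\varepsilon>0$. The notation $A\lessapprox B$ means $A\leq C_\varepsilon R^{C\varepsilon}B$, with $C$ independent of $\varepsilon$. A function is \emph{negligible} if its $L^2$ norm is $O(R^{-N})$ for all $N$. All constants are independent of $\lambda>0$.

\begin{prop}\label{propT}
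Let $p_c<p<\infty$, with $p\leq4$ if $m=1$. Then $\|T\|_{L^p(\lambda\Omega)\to L^p(\lambda\Omega)}\lessapprox R^{d\alpha-\frac12}$.
\end{prop}

This gives the sufficiency part of both theorems. Indeed, write $T=\beta_1(\sqrt H)T$ with $\beta_1\in C_0^\infty$ even and equal to $1$ on $[\frac12,2]$. Then \eqref{kernelT} yields
\[
\|T\|_{L^\infty\to L^\infty}\lessapprox 1+R^{d/p}\|T\|_{L^p\to L^p}\lessapprox R^{(d-1)/2}.
\]
Interpolating between $2$, $p$ and $\infty$, letting $p\downarrow p_c$ and using duality, we get $\|T\|_{L^p\to L^p}\lessapprox R^{\delta_c}$ for all $p$. The sum over $R$ converges when $\delta>\delta_c$.

By \eqref{kernelT} again, it suffices to prove Proposition \ref{propT} for $f$ supported in a ball $\cQ$ of radius $R$. Let $F=Tf$, and let $\underline F$ be its extension by zero to $\R^d$. If $\nu$ is the unit normal pointing away from the obstacle, then
\begin{equation}\label{Kirch}
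(-\Delta-1)\underline F=\underline{(H-1)F}-\partial_\nu F\,d\sigma ,
\end{equation}
where $d\sigma$ is the surface measure of the boundary. Choose a smooth dyadic partition $1=\sum_\ell\pi_\ell(\xi)$, with $\ell\in\{1\}\cup\{8,16,\dots,R\}$, such that on the support of $\pi_\ell$
\[
\big||\xi|-1\big|\geq\tfrac18\ \ (\ell=1),\qquad \tfrac1{2\ell}\leq\big||\xi|-1\big|\leq\tfrac2\ell\ \ (8\leq\ell<R),\qquad \big||\xi|-1\big|\leq\tfrac2R\ \ (\ell=R).
\]
Set $F_\ell=\pi_\ell(D)\underline F$. Since $F=\beta_1(\sqrt H)\sum_\ell F_\ell|_{\lambda\Omega}$, we are reduced to proving
\begin{equation}\label{goal}
\|F_1\|_{L^2}+\sup_{\ell\geq8}\|F_\ell\|_{L^p}\lessapprox R^{d\alpha-\frac12}\|f\|_{L^p}.
\end{equation}

The remaining sections are arranged as follows. In Section \ref{secnormal} we estimate the last term of \eqref{Kirch} and deduce $L^2$ bounds for $F_\ell$. These suffice for compact obstacles, treated in Section \ref{seccomp}. Section \ref{seccyl} proves \eqref{goal} for cylinders. Section \ref{secnec} contains the counterexamples, and the Appendix collects the classical tools.

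\section{Estimates for the normal derivative, for all transverse frequencies}\label{secnormal}

In this section $K$ is not dilated. Let $\Gamma=\partial K$, and let $H_K$ be the Dirichlet Laplacian on $\R^n\setminus K$. Given an energy $E\in\R$ and $\eta>0$, set
\[
Q_\eta(u)=\eta^{-1/2}\|(-\Delta-E)u\|_{L^2}+\eta^{1/2}\|u\|_{L^2},
\]
where the norms are taken over the set on which $u$ is defined.

\begin{prop}\label{propnormal}
Let $0<\eta\leq\eta'\leq\lambda^2$ and $E\leq\lambda^2$. For $u\in D(H_K)$ and $v\in H^2(\R^n)$,
\[
\Big|\int_\Gamma\partial_\nu u\,\bar v\,d\sigma\Big|\lesssim\log^{1/2}(2+\lambda^2/\eta')\,Q_\eta(u)\,Q_{\eta'}(v),
\]
with a constant depending only on $K$.
\end{prop}

\begin{cor}\label{corL2}
For all $\ell$ we have $\|F_\ell\|_{L^2}\lessapprox(\ell/R)^{1/2}\|f\|_{L^2}$.
\end{cor}

\begin{proof}
The case $\ell=R$ is trivial. Otherwise undo the dilation, and put $\eta=\lambda^2/R$ and $\eta'=\lambda^2/\ell$. Then $\|(H-\lambda^2)F\|_{L^2}\lesssim\eta\|f\|_{L^2}$. Let $h$ have unit $L^2$ norm and Fourier support in $\{||\xi|^2-\lambda^2|\gtrsim\eta'\}$, and let $v=(-\Delta-\lambda^2)^{-1}h$. By \eqref{Kirch},
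\[
\la\underline F,h\ra=\la(H-\lambda^2)F,v\ra_{L^2(\Omega)}-\int_{\partial\Omega}\partial_\nu F\,\bar v\,d\sigma .
\]
The first term is $O(\eta/\eta')\|f\|_{L^2}$. In the second, take the Fourier transform in $z$ if $m=1$, apply Proposition \ref{propnormal} with $E=\lambda^2-\vartheta^2$, and use Cauchy--Schwarz in $\vartheta$. This gives the bound $\log^{1/2}(2+\ell)(\eta/\eta')^{1/2}\|f\|_{L^2}$.
\end{proof}

The rest of the section proves Proposition \ref{propnormal}. By density we take $u$ and $v$ smooth.

\subsection{Local bounds and normal coordinates}
Fix a ball $\cB$ containing a neighborhood of $K$, and let $k=(1+\max(E,0))^{1/2}$.

\begin{lemma}\label{lemloc}
For $u\in D(H_K)$ or $u\in H^2(\R^n)$, and any $\eta>0$,
\[
k\|u\|^2_{L^2(\cB)}+k^{-1}\|\nabla u\|^2_{L^2(\cB)}\lesssim Q_\eta(u)^2 .
\]
\end{lemma}

\begin{proof}
Let $P$ be $H_K$ or the free operator $-\Delta$, with spectral measure $dE_P$, and let $\chi\in C_0^\infty(\R^n)$. Then $\|\chi\,dE_P(\mu)\chi\|\lesssim(1+\mu)^{-1/2}d\mu$ on $[0,\infty)$. For the free operator this is the trace theorem on spheres, since $n\geq2$. For $H_K$ it follows from the bound $\|\chi(H_K-\mu\pm i0)^{-1}\chi\|\lesssim(1+\mu)^{-1/2}$, which holds at all frequencies outside a nonempty smooth nontrapping obstacle \cite[Section 2]{BGT}. Hence
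\[
\eta\|\chi(P-E-i\eta)^{-1}\|^2\lesssim\int_0^\infty\frac{\eta\,(1+\mu)^{-1/2}}{(\mu-E)^2+\eta^2}\,d\mu\lesssim k^{-1}.
\]
This bounds the first term. For the second, pair $(P-E)u$ with $\chi^2u$ and integrate by parts.
\end{proof}

Let $\kappa(y)=d\nu(y)\geq0$ be the shape operator of $\Gamma$. We use the coordinates $x=y+r\nu(y)$, with $y\in\Gamma$ and $|r|\leq4r_0$, where $r_0$ is small depending only on $K$. Set $Uv=\det(1+r\kappa)^{1/2}v(y+r\nu(y))$. Then $U(-\Delta)=(L+V)U$, where $V$ is a smooth real function and
\[
L=D_r^2-\operatorname{div}_\Gamma(1+r\kappa)^{-2}\nabla_\Gamma=D_r^2-\Delta_\Gamma+\cG^*(-2r+r^2c)\cG .
\]
Here $D_r=-i\partial_r$, $\cG=\kappa^{1/2}\nabla_\Gamma$ and $c=\kappa(3+2r\kappa)(1+r\kappa)^{-2}$. Let $\zeta\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. We only apply $L$ to functions supported in $|r|\leq2r_0$, so we replace $c$ by $\zeta(r/2r_0)c$.

On each half-line $\R_\pm$, let $A=-i(r\partial_r+\frac12)$, so that $e^{itA}g(r)=e^{t/2}g(e^tr)$. Write
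\[
\|g\|_{(s)}=\|\la A\ra^sg\|_{L^2(\R_\pm\times\Gamma)},\qquad s=\pm1.
\]
Since $\|g\|_{(1)}\sim\|g\|_{L^2}+\|r\partial_rg\|_{L^2}$, multiplication by a function $e$ with $|e|+|r\partial_re|\lesssim1$ is bounded for both norms. Define
\[
\cP_\pm(\psi)=\|\partial_r\psi\|_{(-1)},\qquad\cF_\pm(\psi)=\big\||r|^{1/2}\cG\psi\big\|_{(-1)},
\]
where the sign indicates the half-line.

Let $b(\tau)=\arctan(\tau/3)=\int_0^\infty e^{-3t}\sin(t\tau)\,dt/t$ and $\sB=b(A)$. For real $\tau$ and $a\in\{\frac12,1\}$,
\begin{equation}\label{Imb}
\Im b(\tau+ia)=\frac14\log\frac{\tau^2+(3+a)^2}{\tau^2+(3-a)^2}\sim\la\tau\ra^{-2}.
\end{equation}
Inner products are linear in the first argument.

\begin{lemma}\label{lemcomm}
There are $c_0,C,b_0>0$ such that, for $\psi$ smooth on the closed half-line and supported in $|r|\leq2r_0$,
\begin{align*}
\Im\la L\psi,\sB\psi\ra_{\R_+\times\Gamma}&\geq c_0\cP_+(\psi)^2+c_0\cF_+(\psi)^2+b_0\Re\la\partial_r\psi(0),\psi(0)\ra_\Gamma,\\
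\Im\la L\psi,\sB\psi\ra_{\R_-\times\Gamma}&\geq c_0\cP_-(\psi)^2-C\cF_-(\psi)^2-b_0\Re\la\partial_r\psi(0),\psi(0)\ra_\Gamma.
\end{align*}
\end{lemma}

\begin{proof}
The integral formula for $b$ gives
\[
\partial_r\sB=b(A-i)\partial_r,\qquad|r|^{1/2}\sB=b(A+\tfrac i2)|r|^{1/2},\qquad(\sB\psi)(0)=-ib_0\psi(0),
\]
with $b_0=\operatorname{artanh}\frac16$. After one integration by parts, $D_r^2$ contributes $\la\Im b(A+i)\partial_r\psi,\partial_r\psi\ra$ and the stated boundary term. The operator $\Delta_\Gamma$ commutes with $\sB$ and contributes nothing.

Put $G=|r|^{1/2}\cG\psi$. The term $-2r$ contributes $\pm2\la\Im b(A+\frac i2)G,G\ra$ on $\R_\pm$. With $e=|r|c$, the term $r^2c$ contributes
\[
\frac1{2i}\big\la\big(b(A-\tfrac i2)e-e\,b(A+\tfrac i2)\big)G,G\big\ra .
\]
In the variable $\log(|r|/r_0)$, the operator $A$ becomes $-i$ times differentiation, and $e/r_0$ is bounded in the Schwartz class. Since $|b'(\tau)|\lesssim\la\Re\tau\ra^{-2}$ for $|\Im\tau|\leq\frac12$, we have
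\[
|b(\tau-\tfrac i2)-b(\tau'+\tfrac i2)|\lesssim\la\tau-\tau'\ra^3\la\tau\ra^{-1}\la\tau'\ra^{-1}.
\]
By Schur's test on the Fourier side, the last contribution is $O(r_0)\|G\|^2_{(-1)}$. We conclude by \eqref{Imb}, taking $r_0$ small.
\end{proof}

\subsection{The two waves in the boundary layer}
Set $w'=\min(r_0,\lambda/\eta')$ and
\[
\psi=\zeta(r/r_0)Uu\quad(r\geq0),\qquad\phi=\zeta(r/w')Uv\quad(r\in\R).
\]

\begin{lemma}\label{lemlayer}
We have $\cP_+(\psi)+\cF_+(\psi)\lesssim Q_\eta(u)$ and
\[
\cP_+(\phi)+\cF_+(\phi)\lesssim\log^{1/2}(2+\lambda^2/\eta')\,Q_{\eta'}(v).
\]
\end{lemma}

\begin{proof}
As $\sB$ is bounded and self-adjoint, $L$ may be replaced by $L-E$ in Lemma \ref{lemcomm}. By Lemma \ref{lemloc},
\[
\|(L-E)\psi\|\|\psi\|\lesssim\|(H_K-E)u\|\|u\|+\|u\|_{H^1(\cB)}\|u\|_{L^2(\cB)}\lesssim Q_\eta(u)^2.
\]
Since $\psi(0)=0$, the first claim follows.

Write $Q=Q_{\eta'}(v)$. We also have
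\begin{equation}\label{errphi}
\|(L-E)\phi\|\|\phi\|\lesssim Q^2+\big(w'^{-1}\|\nabla v\|_{L^2(\cB)}+w'^{-2}\|v\|_{L^2(\cB)}\big)\|v\|_{L^2(\cB)}\lesssim Q^2 .
\end{equation}
If $w'=r_0$, this is Lemma \ref{lemloc}. If $w'=\lambda/\eta'$, it follows from $\|v\|^2\leq Q^2/\eta'$, $\|\nabla v\|^2\lesssim\lambda^2Q^2/\eta'$ and $\eta'\leq\lambda^2$. Add the two inequalities of Lemma \ref{lemcomm} for $\phi$. The boundary terms cancel, so
\[
\cP_+(\phi)^2+\cF_+(\phi)^2\lesssim Q^2+\cF_-(\phi)^2 .
\]

To bound $\cF_-(\phi)$, we compute $\Im\la L\phi,b(aD_r)\phi\ra$ on the whole line, for $0<a\leq4r_0$. The terms $D_r^2$ and $\Delta_\Gamma$ contribute nothing. The term $-2r$ contributes
\[
a\la b'(aD_r)\cG\phi,\cG\phi\ra\sim a\|\la aD_r\ra^{-1}\cG\phi\|^2.
\]
The term $r^2c$ contributes $O(r_0)$ times this quantity. This follows from Schur's test, because $r^2c/r_0^2$ is a bump function of $r/r_0$ and
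\[
|b(a\xi)-b(a\xi')|\lesssim a|\xi-\xi'|\la r_0(\xi-\xi')\ra^2\la a\xi\ra^{-1}\la a\xi'\ra^{-1}.
\]
Hence $a\|\la aD_r\ra^{-1}\cG\phi\|^2\lesssim Q^2$ by \eqref{errphi}.

A function $g$ with $\|g\|_{(1)}=1$ splits into smooth dyadic pieces $g_a$, supported in $a/2\leq|r|\leq2a$, with $\sum_aa^{-1}\|\la aD_r\ra|r|^{1/2}g_a\|^2\lesssim1$. By duality,
\[
\cF_-(\phi)^2\lesssim\sum_{a\in2^{\mathbb Z},\ a\leq4w'}a\|\la aD_r\ra^{-1}\cG\phi\|^2 .
\]
The terms with $a\leq1/k$ sum to $O(k^{-1}\|v\|^2_{H^1(\cB)})=O(Q^2)$. There are $O(\log(2+kw'))$ other terms, and $kw'\leq r_0+\lambda^2/\eta'$.
\end{proof}

\subsection{End of the proof of Proposition \ref{propnormal}}
We turn the boundary integral into an integral over the layer by averaging dilates, as in Seeley's extension \cite{Seeley}. For $\varrho\in C_0^\infty(\frac12,1)$, let $\sS_\varrho g(r)=\int\varrho(t)g(tr)\,dt$. This is a Schwartz function of $A$, so
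\begin{equation}\label{Sprop}
\|\sS_\varrho g\|_{(1)}\lesssim\|g\|_{(-1)},\qquad\partial_r\sS_\varrho=\sS_{t\varrho}\partial_r,\qquad r^{\pm1/2}\sS_\varrho=\sS_{t^{\mp1/2}\varrho}\,r^{\pm1/2}.
\end{equation}
Choose $\varrho$ with $\int t\varrho=\int t^{-1}\varrho=1$. Let
\[
\Psi=\sS_\varrho\psi,\qquad w=\min(r_0,\eta'^{-1/2})\leq w',\qquad\zeta_w=\zeta(2r/w).
\]
Then $\Psi(0)=0$ and $\partial_r\Psi(0)=\partial_\nu u$, so Green's formula on $r>0$ gives
\begin{multline}\label{Green}
\int_\Gamma\partial_\nu u\,\bar v\,d\sigma=\la[D_r^2,\zeta_w]\Psi,\phi\ra-\la\zeta_w\Psi,(L-E)\phi\ra\\
+\la\sS_\varrho(L-E)\psi,\zeta_w\phi\ra+\la[L,\sS_\varrho]\psi,\zeta_w\phi\ra .
\end{multline}
By the Poincar\'e inequality, \eqref{Sprop} and Lemma \ref{lemloc},
\[
w^{-1}\|\Psi\|_{L^2(r\leq w)}+\|\partial_r\Psi\|\lesssim\cP_+(\psi),\qquad w^{-1}\|\phi\|+w\|(L-E)\phi\|_{L^2(0\leq r\leq w)}\lesssim Q_{\eta'}(v).
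\]
So the first two terms of \eqref{Green} are $O(\cP_+(\psi)Q_{\eta'}(v))$. The third is bounded by
\[
C\big(\eta^{1/2}Q_\eta(u)+\|u\|_{L^2(\cB)}\big)\|v\|_{L^2(\cB)}\lesssim Q_\eta(u)Q_{\eta'}(v),
\]
because $\eta\leq\eta'$.

For the fourth term, note that $[D_r^2,\sS_\varrho]=-\partial_r\sS_{\varrho_1}\partial_r$ with $\varrho_1=(t-t^{-1})\varrho$. As $\int\varrho_1=0$, integrating by parts produces no boundary term, and
\[
|\la\sS_{\varrho_1}\partial_r\psi,\partial_r(\zeta_w\phi)\ra|\lesssim\cP_+(\psi)\big(\cP_+(\phi)+w^{-1}\|\phi\|\big).
\]
With $e=-2+rc$, the rest of the commutator equals
\[
\big\la\zeta_w\big(e\,\sS_{t^{-1/2}\varrho}-\sS_{t^{1/2}\varrho}\,e\big)r^{1/2}\cG\psi,\ r^{1/2}\cG\phi\big\ra ,
\]
which is $O(\cF_+(\psi)\cF_+(\phi))$ by \eqref{Sprop}. Lemma \ref{lemlayer} completes the proof. \qed

\section{Compact obstacle. Bounds when $p\geq2(d+1)/(d-1)$}\label{seccomp}

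We return to the dilated setting of Section \ref{secred}. Since $f$ is supported in $\cQ$, we have $\|f\|_{L^2}\lesssim R^{d\alpha}\|f\|_{L^p}$. Corollary \ref{corL2} therefore gives the bound on $F_1$ in \eqref{goal}, for both values of $m$.

Let $\ell\geq8$ and $p\geq2(d+1)/(d-1)$. Apply the Stein--Tomas theorem on each sphere and Cauchy--Schwarz in the radius. This gives
\[
\|F_\ell\|_{L^p}\lesssim\ell^{-1/2}\|F_\ell\|_{L^2}\lessapprox R^{-1/2}\|f\|_{L^2}\lesssim R^{d\alpha-\frac12}\|f\|_{L^p}.
\]
This proves \eqref{goal} when $m=0$.

\section{Cylinder. Bounds when $p>2(d+2)/d$}\label{seccyl}

Now $m=1$, and $\Omega$, $\Theta$, $K$ denote the dilated sets. Fix $\ell\geq8$. By a finite partition of unity we may assume that $\pi_\ell$ includes a smooth cutoff to a narrow cone. We identify the directions in this cone with their projections on the hyperplane orthogonal to its axis.

Let $s_0\sim\ell^{-1/2}$ be dyadic. Take a smooth partition of unity in the directions, subordinate to the $\frac98$-dilates of the dyadic cubes of side $s_0$. For a dyadic cube $I$ of side $s\in[s_0,1]$, let $P_I$ be the Fourier multiplier given by $\pi_\ell$ times the sum of the cutoffs attached to the subcubes of $I$. Choose a direction $\omega_I$ in its support. Let $\mathcal V_I$ be a tiling of $\R^d$ by boxes of length $\ell$ along $\omega_I$ and width $\ell s$ in the other directions.

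\begin{prop}\label{propdens}
If $I$ has side $s$, $V\in\mathcal V_I$ and $f$ is supported in $\cQ$, then
\[
\|P_I\underline{Tf}\|_{L^2(V)}\lessapprox(\ell/R)^{1/2}(R^ds)^{1/2}\|f\|_{L^\infty}.
\]
\end{prop}

Here $R^ds$ is the volume of a cone of reflected rays, thickened by the angle $s$. We first show that the proposition gives \eqref{goal}. For fixed $s$ the multipliers $P_I$ have bounded overlap, so Corollary \ref{corL2} gives
\[
\sum_{I,V}\|P_I\underline{Tf}\|^2_{L^2(V)}\lessapprox(\ell/R)\|f\|_{L^2}^2.
\]
Interpolating this with Proposition \ref{propdens}, we obtain
\[
\Big(\sum_{I,V}\|P_I\underline{Tf}\|^p_{L^2(V)}\Big)^{1/p}\lessapprox(\ell/R)^{1/2}(R^ds)^{\alpha}\|f\|_{L^p}.
\]
By Lemma \ref{lembil},
\[
\|F_\ell\|_{L^p}\lessapprox R^{d\alpha-\frac12}\sum_ss^{(d+2)\alpha-1}\|f\|_{L^p}.
\]
The sum is bounded because $p>p_c$ means $\alpha>\frac1{d+2}$. This proves \eqref{goal}.

\subsection{Waves issued from a neighborhood of the boundary}
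Fix $I$ and its side $s\gtrsim R^{-1/2}$. Write $\omega=\omega_I$, and let $\vartheta_0$ be the axial component of $\omega$. Set
\[
M=\chi_0\Big(\frac{\sqrt H-1}s\Big)\chi_1\Big(\frac{D_z-\vartheta_0}s\Big),
\]
where $\chi_0\in C_0^\infty(-\frac12,\frac12)$ equals $1$ near $0$, and $\chi_1\in C_0^\infty(\R)$ equals $1$ on a large fixed interval. Each of $M$ and $H^{\pm1/2}M$ is an average of the operators $\cos(t\sqrt H)e^{iz'D_z}$ against a density $O(s^2\la st\ra^{-N}\la sz'\ra^{-N})$. By finite speed of propagation, these operators move supports by $O(1/s)$, up to rapidly decaying tails.

\begin{lemma}\label{lemcone}
Let $1/s\lesssim\rho\lessapprox Rs$, and let $g\in L^2(\Omega)$ be supported in a ball $B(X_0,\rho)$ with $X_0\in\Theta$. For $|t|\leq R^{1+\varepsilon}$,
\[
\|e^{it\sqrt H}Mg\|_{L^1(\cQ)}\lessapprox(R^{d-1}\rho s)^{1/2}\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We may take $\|g\|_{L^2}=1$ and $X_0=0$ in the interior of $\Theta$. Put $u(t)=e^{it\sqrt H}Mg$.

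First, $u(t)$ lies in a slab. Since $H=H_K+D_z^2$, the operator $e^{it\sqrt H}M$ is a convolution in $z$. On the spectral value $\mu$ of $H_K$, its kernel is
\[
\frac1{2\pi}\int e^{i(z\vartheta+t\sqrt{\mu+\vartheta^2})}\chi_0\Big(\frac{\sqrt{\mu+\vartheta^2}-1}s\Big)\chi_1\Big(\frac{\vartheta-\vartheta_0}s\Big)d\vartheta .
\]
The derivative of the phase is $z+t\vartheta_0+O(|t|s)$, its higher derivatives are $O(|t|)$, and the amplitude varies on the scale $s$. As $Rs^2\gtrsim1$, integration by parts shows, uniformly in $\mu$, that the kernel decays rapidly for $|z+t\vartheta_0|\geq R^{1+2\varepsilon}s$. Hence $u(t)$ is negligible outside a slab $Z=\{|z+t\vartheta_0|\lessapprox Rs\}$.

Second, $u(t)$ lies near a sphere. Let $W=H^{-1/2}u$. The mapping property of $H^{j/2}M$ gives $\|\la X\ra H^{j/2}Mg\|_{L^2}\lesssim\rho$ for $j=-1,0,1$. One integration by parts then gives $\||X|\nabla W(0)\|_{L^2}\lesssim\rho$. Since $\partial_tW=iu$, Lemma \ref{lemconf} yields
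\[
\big\|(|X|-|t|)u(t)\big\|_{L^2}\lesssim\rho .
\]
By Cauchy--Schwarz,
\[
\|u(t)\|^2_{L^1(\cQ\cap Z)}\lesssim\int_{\cQ\cap Z}\Big\la\frac{|X|-|t|}\rho\Big\ra^{-2}dX .
\]
As $d\geq3$, a sphere of radius $a$ meets a slab of width $h$ in a set of area $O(a^{d-2}h)$. So the region $|X|\leq2R^{1+\varepsilon}$ contributes $\lessapprox R^{d-2}\cdot Rs\cdot\rho$. The rest of $\cQ$ contributes $O(R^d(\rho/R)^2)\lessapprox R^{d-1}\rho s$.
\end{proof}

We turn to Proposition \ref{propdens}. Let $h=P_Ih_0$, where $h_0$ is supported in $V$ and $\|h_0\|_{L^2}=1$. By duality we must show that
\begin{equation}\label{dual}
\|T(h|_\Omega)\|_{L^1(\cQ)}\lessapprox(R^{d-1}\ell s)^{1/2}.
\end{equation}
The symbol of $P_I$ is a sum of bumps adapted to boxes of size $\ell^{-1}\times(\ell^{-1/2})^{d-1}$, whose short sides point within $O(s)$ of $\omega$. Therefore $h$ and its derivatives are negligible outside the dilate $R^\varepsilon V$.

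The Fourier support of $h$ is within $O(s)$ of $\omega$, and restriction to $\Omega$ commutes with $D_z$. Thus
\begin{equation}\label{Tint}
T(h|_\Omega)=\int c_R(t)\,e^{it\sqrt H}M(h|_\Omega)\,dt,\qquad|c_R(t)|\lesssim_NR^{-1}\la t/R\ra^{-N}.
\end{equation}
Only $|t|\leq R^{1+\varepsilon}$ matters in this integral.

\subsection{Proof of \eqref{dual} when $\ell<R^{1-\varepsilon}s$}
Suppose first that $\dist(V,\Theta)\leq R^{2\varepsilon}\ell$. Up to a negligible error, $h$ is then supported in a ball of radius $\rho\sim R^{2\varepsilon}\ell$ centered in $\Theta$. We have $1/s\lesssim\rho\lessapprox Rs$, so \eqref{dual} follows from \eqref{Tint} and Lemma \ref{lemcone}.

Suppose next that $\dist(V,\Theta)>R^{2\varepsilon}\ell$. As $\ell<R$, we can write $h=(-\Delta-1)^Nh_N$ with $\|h_N\|_{L^2}\lesssim\ell^N$, where $h_N$ is concentrated in $R^\varepsilon V$ just as $h$ is. A smooth truncation $\tilde h_N$ of $h_N$ is compactly supported in $\Omega$, and $h|_\Omega-(H-1)^N\tilde h_N$ is negligible. Moreover
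\[
\|T(H-1)^N\tilde h_N\|_{L^2}\lesssim(\ell/R)^N\leq R^{-N\varepsilon}.
\]
Hence $T(h|_\Omega)$ is negligible.

\subsection{Proof of \eqref{dual} when $\ell\geq R^{1-\varepsilon}s$}
Split $h=\sum_qh_q$ by a Schwartz partition of unity adapted to cubes of side $Rs$ with centers $X_q$. We choose it with Fourier support in a ball of radius $c/(Rs)\lesssim s$, where $c$ is small. Each $h_q$ then has Fourier support in $\frac12\leq|\xi|\leq2$, within $O(s)$ of $\omega$. Up to a negligible error only $\lessapprox\ell/(Rs)$ terms occur, and so $\sum\|h_q\|_{L^2}\lessapprox(\ell/(Rs))^{1/2}$. In view of \eqref{Tint}, it suffices to prove
\begin{equation}\label{onecube}
\|e^{it\sqrt H}M(h_q|_\Omega)\|_{L^1(\cQ)}\lessapprox R^{d/2}s\|h_q\|_{L^2}+O(R^{-N}),\qquad|t|\leq R^{1+\varepsilon}.
\end{equation}
We treat $t\geq0$; the other sign is identical.

Let $\rho=R^{1+2\varepsilon}s$. By nonstationary phase, the free wave $v(t)=e^{it|D|}h_q$ is negligible outside $B(X_q-t\omega,\rho)$. Let $t_*$ be the first $t\geq0$ at which $\dist(X_q-t\omega,\Theta)\leq2\rho$, with $t_*=\infty$ if there is none.

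We claim that $e^{it\sqrt H}(h_q|_\Omega)-v(t)|_\Omega$ is negligible for $t\leq\min(t_*,R^{1+\varepsilon})$. Let $\chi_2\in C_0^\infty(0,\infty)$ equal $1$ on $[\frac12,2]$. For $|t'|\leq1$, the operator $e^{it'\sqrt H}\chi_2(\sqrt H)$ is an average of $\cos(t''\sqrt H)$ against a Schwartz density. By finite speed of propagation, it agrees with its free counterpart, up to a negligible error, on functions supported at distance at least $\rho$ from $\Theta$. Apply this to $v(t)$ for $t<t_*$, first with $t'=0$ and then with general $t'$. It follows that $e^{it'\sqrt H}(v(t)|_\Omega)-v(t+t')|_\Omega$ is negligible. The claim follows by iterating $O(R^{1+\varepsilon})$ times.

If $t\leq t_*$, then $M(v(t)|_\Omega)$ is negligible outside a ball of radius $2\rho$. Cauchy--Schwarz gives \eqref{onecube}, since $\rho^{d/2}\lessapprox R^{d/2}s$.

If $t>t_*$, we note that $v(t_*)$ is negligible outside a ball of radius $4\rho$ centered in $\Theta$. Lemma \ref{lemcone} at time $t-t_*$ gives the bound $(R^{d-1}\rho s)^{1/2}\lessapprox R^{d/2}s$.

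This proves \eqref{onecube}, and with it Propositions \ref{propdens} and \ref{propT}. \qed

\section{High-frequency case. Counterexamples when $\delta<\delta_c$}\label{secnec}

The obstacle is again fixed. Assume that $S^\delta_\lambda$ is bounded on $L^p$, uniformly for $\lambda\geq\lambda_0$. By duality we may take $1\leq p<2$. We show that $\delta\geq\delta_c$.

\subsection{Reductions}\label{secnecred}
We first transplant, as in \cite{KST}. The dilates of $\Omega$ by $\lambda$ about an interior point exhaust $\R^d$. By finite speed of propagation, $\beta(\sqrt H)g\to\beta(|D|)g$ in $L^2$ on these domains, for $g\in C_0^\infty$ and even $\beta\in C_0^\infty$. By uniform approximation the same holds for $\beta(\tau)=(1-\tau^2)_+^\delta$. Fatou's lemma shows that the Euclidean means are bounded on $L^p$. Hence $\delta>d\alpha-\frac12$ by \cite{Herz}.

It remains to prove $\delta\geq\frac{n-1}2\alpha$. We may assume $(n-1)\alpha\leq2$, since otherwise the condition just obtained is stronger.

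We may also assume $m=0$, by de Leeuw's argument \cite{dL}. Indeed, rescaling $z$ shows that the operators $(1-(H_K+a^2D_z^2)/\lambda^2)_+^\delta$, $a>0$, all have the same norm on $L^p$. They converge strongly in $L^2$ to $(1-H_K/\lambda^2)^\delta_+$ as $a\to0$.

Finally we pass to the resolvent; see \cite{HS} for a general study of this link. For $\Im k^2>0$ and $\mu_0\geq0$,
\[
(\mu_0-k^2)^{-1}=(1+\delta)\int(\mu-\mu_0)_+^\delta(\mu-k^2)^{-2-\delta}\,d\mu .
\]
Let $k=\lambda+ib$, with $\lambda$ large and $0<b\leq1$. Insert a smooth, compactly supported cutoff in $\mu$, equal to $1$ on $[0,\lambda_0^2]$. The part carrying the cutoff is a smooth multiplier, of norm $O(\lambda^{-4})$ on $L^p$ by Lemma \ref{lemkernel}. The other part is an integral of the operators $\mu^\delta S^\delta_{\sqrt\mu}$ with $\mu\geq\lambda_0^2$. Thus
\begin{equation}\label{resol}
\|(H-k^2)^{-1}g\|_{L^p}\lesssim\lambda^{2\delta}(\lambda b)^{-1-\delta}\|g\|_{L^p},\qquad g\in L^2\cap L^p .
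\end{equation}

\subsection{A parallel beam reflected into a cone}\label{secbeam}
Choose a point of $K$ farthest from some fixed point. The curvature of $\Gamma$ is positive definite there. We take this point as origin, with coordinates $x=(x_1,x')$ such that $K\subset\{x_1\leq0\}$. Near $0$ the boundary is $x_1=-q(x')$, with $q(0)=0$, $\nabla q(0)=0$ and $\nabla^2q(0)>0$.

A ray of direction $-e_1$ hitting $y=(-q(y'),y')$ is reflected into the ray $y+t\omega(y')$, $t\geq0$, where $\omega=-e_1+2(e_1\cdot\nu)\nu$. Along this ray,
\[
x'=y'+(x_1+q(y'))\frac{\omega'}{\omega_1},\qquad\frac{\partial x'}{\partial y'}=I+2x_1\nabla^2q(0)+O\big(|y'|(1+|x_1|)\big).
\]
For $|y'|\leq c$ with $c$ small, the symmetric part of this matrix is $\gtrsim1+t$. So $(y',t)$ are coordinates on the union of the reflected rays. Their Jacobian satisfies $j(y',t)\sim(1+t)^{n-1}$, and $\partial_x^\gamma y'=O((1+t)^{-|\gamma|})$.

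Let $a\in C_0^\infty(|y'|<c)$ equal $1$ near $0$, and set
\[
S=q(y')+t,\qquad A_0=a(y')\big(j(y',0)/j(y',t)\big)^{1/2}.
\]
These solve the eikonal and transport equations $|\nabla S|=1$ and $2\nabla S\cdot\nabla A_0+A_0\Delta S=0$. On the boundary $S=-x_1$ and $A_0=a$. Moreover $|\Delta A_0|\lesssim(1+t)^{-(n+3)/2}$.

Take $k=\lambda+i/\lambda$ and
\[
W=e^{-ikx_1}a(x')\zeta(x_1/\lambda)\,1_{x_1\geq-q(x')}-e^{ikS}A_0 .
\]
This function is smooth on $\overline\Omega$, vanishes on $\Gamma$ and decays exponentially. So $W\in D(H)$. The first term contributes $O(1)$ to $(H-k^2)W$, on a set of measure $O(\lambda)$. The second contributes $e^{ikS}\Delta A_0$. Since $(n-1)\alpha\leq2$, we get
\[
\|(H-k^2)W\|_{L^p}\lesssim\lambda^{1/p}.
\]
On the other hand, $|W|\gtrsim\lambda^{-(n-1)/2}$ on a subset of $\{t\sim\lambda\}$ of measure $\sim\lambda^n$. Applying \eqref{resol} with $b=1/\lambda$ gives
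\[
\lambda^{\frac np-\frac{n-1}2}\lesssim\lambda^{2\delta+\frac1p}.
\]
Hence $\delta\geq\frac{n-1}2\alpha$. This proves Theorem \ref{thmcomp}, and all of Theorem \ref{thmcyl} except its last sentence.

\subsection{A plane reflected into an open set, $d=3$}
The local statement rests on a compression of rays, of the kind found by J.~Bourgain \cite{Bou} and by W.~Minicozzi and C.~Sogge \cite{MS}. Let $d=3$ and $m=1$. We keep the coordinates of Section \ref{secbeam} in the cross-section, so that $X=(x_1,x_2,z)$.

Let $\cB=B(0,3)$, and assume only that $1_\cB S^\delta_\lambda1_\cB$ is uniformly bounded on $L^p$ for large $\lambda$. The arguments of Section \ref{secnecred} still give $\delta>3\alpha-\frac12$. They also give
\begin{equation}\label{resolloc}
\|1_\cB(H-k^2)^{-1}1_\cB\|_{L^p\to L^p}\lesssim\lambda^{\delta-1},\qquad k=\lambda+i.
\end{equation}

For small $\gamma$, the directions $\omega_\gamma=(-\cos\gamma,\frac{\sin\gamma}{\sqrt2},-\frac{\sin\gamma}{\sqrt2})$ lie in the plane $\Pi=\{x_2+z=0\}$. Consider the ray of direction $\omega_\gamma$ that hits the boundary at $Y(u)=(-q(u),u,-u)\in\Pi$. Its reflected direction is
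\[
\omega^*(u,\gamma)=\Big(1,\ \frac\gamma{\sqrt2}+2q''(0)u,\ -\frac\gamma{\sqrt2}\Big)+O(u^2+\gamma^2).
\]
At $(0,0,1)$, the map $(u,\gamma,t)\mapsto Y(u)+t\omega^*(u,\gamma)$ has Jacobian of absolute value $\sqrt2\,q''(0)\neq0$. So these reflected rays fill a neighborhood $\mathcal O$ of $(1,0,0)$.

Let $w=\lambda^{-1/2+\varepsilon}$ and $a(X)=\zeta(|X|/c)\zeta((x_2+z)/w)$, with $c$ small. Let $S_\gamma$ be the reflected phase, equal to $\omega_\gamma\cdot X$ on the boundary near $0$. Its rays project onto rays in the cross-section that diverge as in Section \ref{secbeam}. So $S_\gamma$ is smooth for all $t\geq0$, and the ray coordinates have derivatives growing at most polynomially in $t$. Solve the transport equations
\[
2\nabla S_\gamma\cdot\nabla A_j+A_j\Delta S_\gamma=i\Delta A_{j-1},\qquad A_{-1}=0,
\]
with boundary values $A_0=a$ and $A_j=0$ for $j\geq1$. Derivatives of $A_j$ of order $l$ are $O(w^{-2j-l}(1+t)^{C_{j,l}})$. Put
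\[
W_\gamma=e^{ik\omega_\gamma\cdot X}a-e^{ikS_\gamma}\sum_{j\leq N}k^{-j}A_j\in D(H).
\]
Since $|e^{ikS_\gamma}|\lesssim e^{-t}$ and $\lambda w^2=\lambda^{2\varepsilon}$, for $N$ large we have
\[
(H-k^2)W_\gamma=g_\gamma+O_{L^2}(\lambda^{-10}),
\]
where $g_\gamma$ comes from the incident term. It is supported in $\operatorname{supp}a$, a set of measure $O(w)$. As $\omega_\gamma$ is tangent to $\Pi$, we have $|g_\gamma|\lesssim\lambda$.

Let $\gamma$ run over a $c_1w$-net of a small interval, with $c_1$ small. After shrinking $\mathcal O$, each of its points lies on a ray of some $S_\gamma$ that starts where $a=1$. Thus $\sum_\gamma|W_\gamma|^2\gtrsim1$ on $\mathcal O$, while $\sum_\gamma|g_\gamma|^2\lesssim\lambda^2/w$. Apply \eqref{resolloc} to $\sum\pm g_\gamma$, treat the remainder by the $L^2$ resolvent bound, and average over the signs. Khintchine's inequality gives
\[
1\lesssim\lambda^{\delta}w^{\frac1p-\frac12}=\lambda^{\delta-(\frac12-\varepsilon)\alpha}.
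\]
Hence $\delta\geq\alpha/2$, and Theorem \ref{thmcyl} is proved. \qed

\section{Appendix}

\subsection{Functions of the Dirichlet Laplacian}
\begin{lemma}\label{lemkernel}
Let $\beta$ be either an even function in a bounded subset of $C_0^\infty(\R)$, in which case we set $R=1$, or the even extension of $\chi_R(R(\tau-1))$. Then the kernel of $\beta(\sqrt H)$ is $O((1+|X-Y|/R)^{-N})$ for all $N$, with constants independent of the domain.
\end{lemma}

\begin{proof}
Write $e^{2\tau^2}\beta(\tau)=\int c(t)\cos(t\tau)\,dt$, with $|c(t)|\lesssim R^{-1}\la t/R\ra^{-N}$. The kernel equals
\[
\int c(t)\la\cos(t\sqrt H)p_X,p_Y\ra\,dt,
\]
where $p_X=e^{-H}(X,\cdot)$ is dominated by the free Gaussian. The inner product is $O(1)$. By finite speed of propagation, it is $O(\la X-Y\ra^{-N})$ when $|t|\leq|X-Y|/2$.
\end{proof}

\subsection{Conformal energy}
The following estimate is due to C.~Morawetz \cite{Mor}. We recall the proof to show that its constant does not depend on the obstacle.

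\begin{lemma}\label{lemconf}
Let $d\geq3$, and let $\Theta$ be convex with smooth boundary and with $0$ in its interior. Let $W$ be a smooth, rapidly decaying solution of the Dirichlet wave equation outside $\Theta$. Then
\[
\big\|(|X|-|t|)\partial_tW(t)\big\|_{L^2}\leq C_d\Big(\big\||X|\nabla_{t,X}W(0)\big\|_{L^2}+\|W(0)\|_{L^2}\Big).
\]
\end{lemma}

\begin{proof}
We may take $W$ real and $t\geq0$. Let $\varrho=|X|$ and $\mathcal D=\partial_\varrho+\frac{d-1}{2\varrho}$. Define
\begin{multline*}
\mathcal E(t)=\int_\Omega\frac{(t+\varrho)^2}4(\partial_tW+\mathcal DW)^2+\frac{(t-\varrho)^2}4(\partial_tW-\mathcal DW)^2\\
+\frac{t^2+\varrho^2}2\Big(|\nabla W|^2-|\partial_\varrho W|^2+\frac{(d-1)(d-3)}{4\varrho^2}W^2\Big)\,dX .
\end{multline*}
Multiply the equation by $(t^2+\varrho^2)\partial_tW+2t\varrho\,\mathcal DW$ and integrate. This gives
\[
\mathcal E'(t)=-t\int_{\partial\Omega}(X\cdot\nu)|\partial_\nu W|^2\,d\sigma\leq0.
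\]
All terms of $\mathcal E$ are nonnegative, and the first two dominate $\frac12(t-\varrho)^2|\partial_tW|^2$.
\end{proof}

\subsection{The bilinear estimate}
Let $p>2(d+2)/d$. Let $g,g'$ be supported in caps of $\mathbb S^{d-1}$ of diameter $\lesssim s$, at distance $\sim s$ from each other, with $s$ small. Tao's theorem for elliptic hypersurfaces \cite[Theorem 1.1 and Section 9]{Tao}, rescaled as in \cite{TVV}, states that
\begin{equation}\label{bilinear}
\big\|\widehat{g\,d\sigma}\;\widehat{g'd\sigma}\big\|_{L^{p/2}(\R^d)}\lesssim s^{2(d+1)\alpha-2}\|g\|_{L^2}\|g'\|_{L^2}.
\end{equation}

\begin{lemma}\label{lembil}
Let $2(d+2)/d<p\leq4$. With the notation of Section \ref{seccyl}, for $G\in L^2(\R^d)$,
\[
\|\pi_\ell(D)G\|_{L^p}\lesssim\sum_{s_0\leq s\leq1}\ell^{-1/2}s^{(d+1)\alpha-1}\Big(\sum_{I\text{ of side }s}\ \sum_{V\in\mathcal V_I}\|P_IG\|^p_{L^2(V)}\Big)^{1/p}.
\]
\end{lemma}

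\begin{proof}
Put $G_I=P_IG$. The Whitney decomposition of \cite{TVV} gives
\[
(\pi_\ell(D)G)^2=\sum_s\sum_{I\sim I'}G_IG_{I'}.
\]
Here $I,I'$ have side $s$ and distance $\sim s$, and for $s=s_0$ equal or adjacent cubes are included. For fixed $s$, the product $G_IG_{I'}$ has Fourier support in a cube of side $O(s)$ centered at $2\omega_I$. These cubes have bounded overlap. Interpolation between $L^1$ and $L^2$ therefore gives
\[
\Big\|\sum_{I\sim I'}G_IG_{I'}\Big\|^{p/2}_{L^{p/2}}\lesssim\sum_{I\sim I'}\|G_IG_{I'}\|^{p/2}_{L^{p/2}}.
\]

For $V\in\mathcal V_I$, take a Schwartz function $w_V$ adapted to $V$, with $|w_V|\geq1$ on $V$ and Fourier support in the dual box. Since $\ell s^2\gtrsim1$, the functions $w_VG_I$ and $w_VG_{I'}$ still have Fourier support within $O(1/\ell)$ of the sphere. Their angular supports grow by $O(1/(\ell s))$. We claim that
\[
\|G_IG_{I'}\|_{L^{p/2}(V)}\lesssim\ell^{-1}s^{2(d+1)\alpha-2}\|w_VG_I\|_{L^2}\|w_VG_{I'}\|_{L^2}.
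\]
If $s\lesssim s_0$, this is Bernstein's inequality. If $s\gg s_0$, the two angular supports remain separated. We foliate each Fourier support by translates of the sphere along the axis of the cone, apply \eqref{bilinear}, and use Cauchy--Schwarz in the two translation parameters. This proves the claim.

Finally, raise the claim to the power $p/2$ and sum over $V$ and $I\sim I'$. The boxes of $\mathcal V_I$ and $\mathcal V_{I'}$ are comparable and $w_V$ decays rapidly, so the weights may be replaced by restrictions to the boxes.
\end{proof}

\end{document}
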